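\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\Zs}{\mathcal{Z}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Directed Planar Networks and Their Response Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inverse problem for directed circular planar networks, that is, for Markov chains which are drawn in a disc and need not be reversible. We show that their response matrices are exactly the matrices with zero row sums and non-negative circular minors, which is a converse to a theorem of Fomin. We then determine when two networks have the same response matrix. For electrical networks, this happens exactly when they are related by star-triangle moves. For directed networks, those moves are not enough. We prove that one further move, the elimination of a vertex with two incoming and two outgoing edges, completes the list.
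\end{abstract}

\section{Introduction}

A \textit{circular planar electrical network} is a graph drawn in a disc, with $n$ vertices on the boundary circle and a positive conductance on each edge. Its \textit{response matrix} sends boundary voltages to boundary currents. The inverse problem for these networks was solved by Colin de Verdi\`ere \cite{CdV}, by Colin de Verdi\`ere, Gitler and Vertigan \cite{CGV}, and by Curtis, Ingerman and Morrow \cite{CIM}. The response matrices are the symmetric matrices with zero row sums whose \textit{circular minors} are non-negative. Two networks have the same response matrix if and only if they are related by star-triangle moves and series-parallel reductions. In this paper, we solve the same problem when the edges are directed.

A \textit{directed circular planar network} has a positive rate on each directed edge, with no relation between the rates of opposite edges. It describes a Markov chain, and its response matrix records how the chain passes from one boundary vertex to the next. Electrical networks are the reversible case. An interior vertex can be \textit{eliminated} by joining its in-neighbors directly to its out-neighbors. This preserves the response matrix, but it usually destroys planarity. When both networks are circular planar, we speak of a \textit{star-triangle move} if the vertex has at most three neighbors, and of a \textit{saddle move} if it has two in-neighbors and two other out-neighbors. Series reductions are included among the star-triangle moves. Our main result is Theorem \ref{main}:

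\begin{intro}
Two directed circular planar networks have the same response matrix if and only if they are connected, through circular planar networks, by star-triangle moves and saddle moves.
\end{intro}

The saddle move has no electrical counterpart, and Proposition \ref{saddle} shows that it cannot be omitted. The medial graph arguments of \cite{CGV,CIM} do not carry over, because they turn triangles into stars at will. A directed triangle has six parameters and a directed star has only five. See \cite{BF} for a discussion of this transformation for non-reversible chains.

Following an observation of Ingerman, Fomin \cite{Fom} used loop-erased walks to show that the circular minors of a directed circular planar network are non-negative. The tools developed for our main result also give the converse, which is Theorem \ref{range}:

\begin{intro}
An $n\times n$ matrix is the response matrix of a directed circular planar network if and only if its rows sum to zero and its circular minors are non-negative. The network can be chosen to have at most $n^2$ vertices.
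\end{intro}

Both proofs use Postnikov's plabic graphs \cite{Pos}. Postnikov also solves an inverse problem for directed networks, but his boundary measurements count walks with a sign given by their winding, and they are different from response matrices. We connect the two through \textit{triangulated networks}. These are a combinatorial form of the T-graphs of Kenyon and Sheffield \cite{KS}, who associated planar random walks to generically weighted planar bipartite graphs. The description of local moves by linear relations is related to \cite{AGPR}. We treat arbitrary networks as limits of triangulated ones in which some rates become infinite. We show that every move survives such a limit (Proposition \ref{limitmoves}), which may be useful for other families of Markov chains.

Section 2 introduces the networks and the moves. In Section 3, we define triangulated networks and prove the main result for the generic ones. Section 4 is about limits. In Section 5, we vary a network near its boundary and deduce both theorems.

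\section{Directed Circular Planar Networks}

Fix $n\geq 2$. Indices of boundary vertices are taken modulo $n$.

\begin{definition}
A \textbf{network} $\Gamma$ consists of a finite set of vertices, including \textbf{boundary vertices} $b_1,\dots,b_n$, and a \textbf{rate} $c(u,v)\geq0$ for each ordered pair of distinct vertices. There is an edge $u\to v$ if $c(u,v)>0$. The remaining vertices are \textbf{interior}. We require that:
\begin{enumerate}
\item Every interior vertex has a directed path to the boundary.
\item $\Gamma$ is \textbf{circular planar}: its underlying simple graph can be drawn in a closed disc with $b_1,\dots,b_n$ in clockwise order on the boundary circle.
\end{enumerate}
\end{definition}

The drawing is not part of the data. When a construction produces loops, we discard them, and when it produces parallel edges, we add their rates. Multiplying all the rates out of one interior vertex by a positive constant does not change where the chain jumps, and we regard the result as the same network.

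Let $\gen$ be the matrix with off-diagonal entries $c(u,v)$ and zero row sums. A function $f$ on the vertices is \textit{harmonic} if $\gen f$ vanishes at every interior vertex. Each $u\in\R^n$ is the vector of boundary values of a unique harmonic function $f$.

\begin{definition}
The \textbf{response matrix} $L$ of $\Gamma$ is defined by $(Lu)_i=(\gen f)(b_i)$. It is the Schur complement of the interior block of $\gen$.
\end{definition}

For $i\neq j$, the entry $L_{ij}$ is the rate at which the chain leaves $b_i$ on an excursion that next meets the boundary at $b_j$. The matrix $L$ lies in the space $\Zs$ of real $n\times n$ matrices with zero row sums.

\begin{definition}
Sequences $P=(p_1,\dots,p_k)$ and $Q=(q_1,\dots,q_k)$ form a \textbf{circular pair} if $p_1,\dots,p_k,q_k,\dots,q_1$ are distinct and in clockwise or counterclockwise order. The corresponding \textbf{circular minor} is $L[P;Q]=\det(L_{p_\alpha q_\beta})$. We write $\Omega^{\geq0}$ and $\Omega^{>0}$ for the sets of $L\in\Zs$ whose circular minors are all non-negative and all positive, respectively.
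\end{definition}

\begin{theorem}[{\cite[Section 7]{Fom}}]\label{fomin}
The response matrix of every network lies in $\Omega^{\geq0}$.
\end{theorem}

\begin{definition}
To \textbf{eliminate} an interior vertex $w$ is to delete it and replace the other rates by
\[
c'(u,v)=c(u,v)+\frac{c(u,w)\,c(w,v)}{\sum_x c(w,x)}.
\]
Suppose that the result is circular planar. The elimination and its inverse are called \textbf{star-triangle moves} if $w$ has at most three neighbors. They are called \textbf{saddle moves} if $w$ has exactly two in-neighbors and two out-neighbors, and these four vertices are distinct. A \textbf{move} is either of these.
\end{definition}

Elimination is a Schur complement. It therefore preserves the response matrix and the values of harmonic functions at the remaining vertices.

\begin{proposition}\label{saddle}
For $n\geq4$, there are two networks with the same response matrix which are not connected by star-triangle moves.
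\end{proposition}

\begin{proof}
Let $\Gamma$ have one interior vertex $w$ and the edges $b_1\to w$, $b_3\to w$, $w\to b_2$ and $w\to b_4$. Eliminating $w$ gives a network $\Gamma'$ whose edges form the square $b_1b_2b_3b_4$. There are vertex-disjoint directed paths from $b_1$ to $b_2$ and from $b_3$ to $b_4$ in $\Gamma'$, but not in $\Gamma$.

The existence of such paths is invariant under star-triangle moves. Indeed, disjoint paths remain after any elimination. Conversely, the new edges created by a star-triangle move lie within a set of three vertices, so at most one of two disjoint paths can use them. That path can be rerouted through the eliminated vertex.
\end{proof}

We will often use the following consequence of the definition.

\begin{lemma}\label{contract}
If an interior vertex $q$ has only one out-neighbor, then the elimination of $q$ is a composition of star-triangle moves. Their number is at most twice the number of vertices.
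\end{lemma}

\begin{proof}
Let $y$ be the out-neighbor. While $q$ has more than three neighbors, choose two of them which are consecutive around $q$ and different from $y$. Redirect their edges from $q$ to a new vertex whose only out-neighbor is $q$. This is a star-triangle move. When $q$ has at most three neighbors, eliminate it. Then eliminate the new vertices in the reverse of the order in which they were created. Each has three neighbors at that time, and each of these eliminations contracts an edge, so it preserves planarity.
\end{proof}

\section{Parametrization by Plabic Graphs}

\subsection{Triangulated Networks}

Consider a $2n$-gon with corners $b_1,a_1,b_2,a_2,\dots,b_n,a_n$ in clockwise order. A \textit{bicolored triangulation} is a subdivision of this polygon into black and white triangles. It may have vertices inside the polygon, multiple edges and loops, but it does not subdivide the sides of the polygon.

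\begin{definition}
Take a bicolored triangulation and numbers $\rho_1,\dots,\rho_n>0$. In each black triangle, choose a corner, called its \textbf{apex}, and a \textbf{parameter} $\theta\in(0,1)$. Suppose that no $b_i$ is an apex and that every other vertex is an apex exactly once. Give each apex edges of rates $\theta$ and $1-\theta$ to the other two corners of its triangle. Give $b_i$ an edge of rate $\rho_i$ to $a_i$. If every vertex has a directed path to some $b_i$, the result is a \textbf{triangulated network}.
\end{definition}

Note that the $a_i$ are interior vertices of the network. Let $\varphi$ be the $\R^n$-valued harmonic function for which $\varphi(b_i)$ is the $i$th standard basis vector. Let $H$ be the matrix with rows $\varphi(a_1),\dots,\varphi(a_n)$. Then
\begin{equation}\label{LH}
L=\diag(\rho)(H-I).
\end{equation}
The map $\varphi$ sends the corners of a black triangle to collinear points, with the apex between the other two.

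\begin{example}
Let $n=2$. Cut the square along $b_1b_2$ and color both triangles black. Their apexes must be $a_1$ and $a_2$. If $a_1\to b_2$ has rate $\theta_1$ and $a_2\to b_1$ has rate $\theta_2$, then $L_{12}=\rho_1\theta_1$ and $L_{21}=\rho_2\theta_2$.
\end{example}

An interior vertex $v$ is \textit{dominated} by a vertex $w\neq v$ if every directed path from $v$ to the boundary contains $w$. A triangulated network is \textit{generic} if no vertex is dominated and its parameters are algebraically independent over $\mathbb{Q}$.

\begin{lemma}\label{distinct}
If $\varphi$ is non-constant on every black triangle, then no vertex is dominated. If a triangulated network is generic, then its triangulation has no loops and $\varphi$ is injective.
\end{lemma}

\begin{proof}
Suppose $w$ dominates $v$. Every out-neighbor of $v$ is equal to $w$ or dominated by $w$. Hence $\varphi$ equals $\varphi(w)$ on the triangle with apex $v$. This proves the first claim.

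Now assume that the network is generic. A loop at $w$ would enclose a vertex, which would be dominated by $w$. Let $u\neq v$. No single vertex separates $\{u,v\}$ from the boundary, so Menger's theorem gives disjoint directed paths from $u$ and $v$ to the boundary. If we let the transition probabilities along these paths tend to $1$, then $\varphi(u)$ and $\varphi(v)$ tend to different basis vectors. So $\varphi(u)-\varphi(v)$ is a non-zero rational function of the parameters with rational coefficients. It cannot vanish at algebraically independent values.
\end{proof}

\subsection{Local Moves}

The dual of a bicolored triangulation is a trivalent \textit{plabic graph} with $2n$ boundary vertices. We describe the standard operations on plabic graphs in terms of the triangulation. A \textit{flip} replaces the common edge of two triangles of the same color by the other diagonal of their quadrilateral. A \textit{square move} applies to a vertex inside the polygon which is surrounded by four triangles of alternating colors, and it changes all four colors. The triangulation is \textit{reduced} if no sequence of flips and square moves produces a vertex of degree one or two inside the polygon.

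Trivalent plabic graphs are move-equivalent exactly when they are related by flips and square moves. Thus this is the usual notion of a reduced plabic graph; see \cite[Sections 7.1 and 7.4]{FWZ}.

\begin{lemma}\label{local}
Let $T$ be a generic triangulated network, and apply a flip or a square move to its triangulation. The new triangulation carries a generic triangulated network, with the same $\rho$, which is connected to $T$ by moves. The number of moves is bounded in terms of the number of vertices.
\end{lemma}

\begin{proof}
A flip of white triangles does not change the network.

Consider a flip of black triangles. The images under $\varphi$ of the four corners of the quadrilateral lie on a line. Put the ends of the common edge at $0$ and $1$ on this line. The positions of the other two corners are then non-constant rational functions of two different parameters, so the four points are distinct. Name the corners $\alpha,p,q,\beta$ in their order along the line. The common edge is not $\alpha p$, since then $p$ would be an apex twice. Similarly, it is not $q\beta$. The four remaining possibilities are
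\[
\begin{array}{c|c|c|c|c}
 & \text{cyclic order} & \text{common edge} & \text{out-neighbors of }p & \text{out-neighbors of }q\\ \hline
S_1 & \alpha,p,q,\beta & p\beta & \alpha,\beta & p,\beta\\
S_2 & \alpha,p,q,\beta & \alpha q & \alpha,q & \alpha,\beta\\
S_3 & \alpha,p,\beta,q & pq & \alpha,q & p,\beta\\
S_4 & \alpha,p,\beta,q & \alpha\beta & \alpha,\beta & \alpha,\beta
\end{array}
\]
A flip exchanges $S_1$ with $S_2$, or $S_3$ with $S_4$. In each configuration, we choose the rates which keep $\varphi$ harmonic. They are unique up to rescaling. The old and new parameters generate the same field, so the new triangulated network is generic by Lemma \ref{distinct}.

The edges listed for $S_1$, $S_2$ and $S_3$ can be drawn in the quadrilateral for either cyclic order. Place a new vertex $y$ inside it, with $\varphi(y)=\varphi(q)$, and consider the edges
\[
p\to\alpha,\quad p\to y,\quad q\to y,\quad y\to p,\quad y\to\beta .
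\]
Eliminating $y$ is a star-triangle move which gives $S_1$. Eliminating $q$ by Lemma \ref{contract}, and renaming $y$ as $q$, gives $S_3$. So $S_1$ is connected to $S_3$, and by symmetry so is $S_2$. For the second cyclic order, also take $y$ with $\varphi(y)=\varphi(p)$ and the edges
\[
p\to y,\quad q\to y,\quad q\to\beta,\quad y\to\alpha,\quad y\to\beta .
\]
Eliminating $p$ and renaming $y$ gives $S_1$. Eliminating $y$ is a saddle move which gives $S_4$. This settles both kinds of black flip.

Finally, consider a square move at a vertex $o$ with neighbors $v_1,v_2,v_3,v_4$ in cyclic order. We may assume that the black triangles are $ov_1v_2$, with apex $v_1$, and $ov_3v_4$, with apex $o$. The neighbors of $o$ in the network are $v_1,v_3,v_4$, so eliminating $o$ is a star-triangle move. It leaves edges from $v_1$ to $v_2,v_3,v_4$ with positive rates $r_2,r_3,r_4$ of sum one. After the square move, make $o$ the apex of $ov_2v_3$, with rates proportional to $r_2$ and $r_3$. Make $v_1$ the apex of $ov_4v_1$, with rate $r_4$ to $v_4$ and rate $r_2+r_3$ to $o$. Eliminating $o$ now gives the same network as before. This remains true if $v_1=v_3$ or $v_2=v_4$. The parameters again generate the same field. Consecutive $v_j$ have different values of $\varphi$, so the new network is generic by Lemma \ref{distinct}.
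\end{proof}

\begin{proposition}\label{reduce}
Every generic triangulated network is connected by moves to a generic triangulated network with the same $\rho$ whose triangulation is reduced. The reduced triangulation, and a bound on the number of moves, can be chosen to depend only on the original bicolored triangulation.
\end{proposition}

\begin{proof}
If the triangulation is not reduced, use Lemma \ref{local} to obtain a vertex $o$ of degree at most two inside the polygon. Degree one would require a loop. So $o$ lies in exactly two triangles, both with corners $o,v,w$, and it is the apex of one of them. If the other were black, with apex $v$ say, then $w$ would dominate $o$. Hence the other is white, and no edge enters $o$. Eliminating $o$ simply deletes it. Collapsing the two triangles to a single edge $vw$ gives a generic triangulated network with fewer vertices, and we repeat.
\end{proof}

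\subsection{Pl\"ucker Coordinates of a Triangulated Network}

Take the plabic graph dual to a bicolored triangulation. Number its boundary vertices so that $2i-1$ lies on the side $b_ia_i$ and $2i$ lies on the side $a_ib_{i+1}$, and color them black. On each edge whose ends have the same color, insert a vertex of the other color. This gives a bipartite graph $B$ whose faces are the vertices of the triangulation. If there are $F$ faces and $m$ black triangles, Euler's formula gives
\begin{equation}\label{euler}
k:=\#\{\text{black vertices of }B\}-\#\{\text{white vertices of }B\}=F-1-m.
\end{equation}

Let $\ell$ assign a non-zero real number to each edge of $B$. Let $K$ be the corresponding adjacency matrix, with rows indexed by white vertices and columns by black vertices. We say that $\ell$ has \textit{Kasteleyn signs} if its product along a face with $2d$ edges has sign $(-1)^{d-1}$ for every interior face, and sign $(-1)^d$ for every boundary face other than $b_1$. For a set $J$ of $k$ boundary vertices, let $D_J$ be the sum of the weights $\prod|\ell(e)|$ of all matchings which cover exactly the vertices outside $J$.

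We need the following standard results. The first is Kasteleyn's theorem for a disc; see \cite{Spe,AGPR}. Our signs are adapted to the kernel of $K$, and negating every second boundary column gives the signs adapted to its row space. For the others, see \cite[Sections 12, 13, 16 and 17]{Pos} and \cite{Lam1}.

\begin{theorem}\label{postnikov}
\leavevmode
\begin{enumerate}
\item If $\ell$ has Kasteleyn signs, the minor of $K$ which omits the columns $J$ is $\pm D_J$. If some $D_J$ is non-zero, the projection of $\ker K$ to the boundary coordinates is the point of $\Gr(k,2n)$ with Pl\"ucker coordinates $D_J$. It is called the \textbf{boundary measurement} of $|\ell|$.
\item If $B$ is reduced, the boundary measurement is a bijection from positive edge weights, modulo rescaling at interior vertices, onto a positroid cell of dimension $F-1$. The positroid cells partition the totally non-negative Grassmannian, and reduced graphs with the same cell are move-equivalent.
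\item The totally positive points form one cell. A totally non-negative point is totally positive if its Pl\"ucker coordinates indexed by cyclic intervals are all non-zero.
\end{enumerate}
\end{theorem}

Put $\sigma_{2i-1}=\sigma_{2i}=(-1)^i$. Call $\ell$ \textit{balanced} if it sums to zero at every interior black vertex and equals $\sigma_j$ on the edge at boundary vertex $j$. At a trivalent black vertex, the values of a balanced $\ell$ are proportional to $(\theta,1-\theta,-1)$ for some $\theta\in(0,1)$. Declare the corner between the two sides of equal sign to be the apex, and give the edges along these sides rates inversely proportional to $|\ell|$. In this way, balanced functions, up to rescaling at interior black vertices, correspond to choices of an apex and a parameter in every black triangle.

The two edges at a corner of an interior black vertex have the same sign if that corner is an apex, and opposite signs otherwise. Suppose a face with $2d$ edges is an apex $s$ times. The product of $\ell$ along it has sign $(-1)^{d-s}$ if the face is interior, and sign $\sigma_j\sigma_{j+1}(-1)^{d-1-s}$ if it lies between boundary vertices $j$ and $j+1$. This proves:

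\begin{lemma}\label{parity}
A balanced $\ell$ has Kasteleyn signs if and only if each of $b_2,\dots,b_n$ is an apex an even number of times, and each vertex other than $b_1,\dots,b_n$ is an apex an odd number of times.
\end{lemma}

Let $f$ be a function on the faces of $B$. Direct each edge $e$ from black to white, and let $df(e)$ be the value of $f$ on its left minus the value on its right. The functions $df$ are exactly the functions on edges which sum to zero at every interior vertex. The function $f$ satisfies the averaging condition of every black triangle if and only if $df(e)=\ell(e)x(b)$, where $b$ is the black end of $e$, for some function $x$ on the black vertices. Hence, for balanced $\ell$,
\begin{equation}\label{kernel}
\{\text{harmonic functions}\}/\{\text{constants}\}\cong\ker K.
\end{equation}

For a triangulated network, $m=F-n$, so $k=n-1$. By \eqref{kernel}, this is also the dimension of $\ker K$, so the rows of $K$ are independent. The kernel projects isomorphically onto
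\[
W_H=\left\{x\in\R^{2n}\;\middle|\;x_{2i-1}=(-1)^i\big((Hu)_i-u_i\big),\ \ x_{2i}=(-1)^i\big(u_{i+1}-(Hu)_i\big)\text{ for some }u\in\R^n\right\}.
\]
By Lemma \ref{parity} and Theorem \ref{postnikov}, the space $W_H$ is the boundary measurement of $|\ell|$. We can now prove the generic case of the main result.

\begin{proposition}\label{generic}
Two generic triangulated networks with the same $\rho$ and the same response matrix are connected by moves. The number of moves is bounded in terms of their bicolored triangulations.
\end{proposition}

\begin{proof}
By Proposition \ref{reduce}, we may assume that both triangulations are reduced. By \eqref{LH}, the networks have the same $H$, and so the same boundary measurement. Their triangulations are therefore related by flips and square moves. By Lemma \ref{local}, we may assume that they are equal.

We now have two balanced functions $\ell$ and $\ell'$ on one reduced graph $B$. By Theorem \ref{postnikov}, $|\ell|$ and $|\ell'|$ differ by rescaling at interior vertices. The signs of $\ell'/\ell$ have product $+1$ along every face except possibly $b_1$, hence along every cycle and every path between boundary vertices. So the signs also differ by rescaling at interior vertices. Thus $\ell'(e)=z(w)\ell(e)y(b)$ for each edge $e$ with white end $w$ and black end $b$, where $y=1$ on the boundary.

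Both functions are balanced, so $zK=(1,\dots,1)K$. The rows of $K$ are independent, so $z=1$. Hence $\ell$ and $\ell'$ are proportional at each black vertex, and the two networks are equal.
\end{proof}

\section{Limits of Networks}

We now define the limit of a sequence of networks whose rates may tend to zero or infinity at different speeds. Let $\kappa$ be the diagonal matrix with entry $1$ at boundary vertices and $0$ elsewhere, and let $G=(\kappa-\gen)^{-1}$. This is the Green function of the chain which is killed at rate one while it is on the boundary. Its boundary block is $(I-L)^{-1}$. Put
\[
h(u,v)=\frac{G(u,v)}{G(v,v)},\qquad N(u,v)=G(u,u)\,c(u,v).
\]
For the killed chain started at $u$, these are the probability of visiting $v$ and the expected number of jumps from $u$ to $v$. They are unaffected by rescaling the rates out of an interior vertex. We have $h(u,w)\geq h(u,v)h(v,w)$, and $h$ is the inverse of the matrix $M=\diag(G(u,u))(\kappa-\gen)$.

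\begin{definition}
A sequence of networks on a fixed directed graph \textbf{converges} if its response matrices converge and all the numbers $h(u,v)$ and $N(u,v)$ converge in $[0,\infty]$. In this case, write $u\approx v$ if both $h(u,v)$ and $h(v,u)$ tend to $1$. The vertices of the \textbf{limit} are the classes of this equivalence relation. The rate from a class $C$ to another class $C'$ is
\[
\frac1{g_C}\lim\sum_{u\in C,\ v\in C'}N(u,v),
\]
where $g_C=\lim G(b_i,b_i)$ if $b_i\in C$, and $g_C=1$ if $C$ contains no boundary vertex.
\end{definition}

Any sequence of networks with boundedly many vertices and convergent response matrices has a convergent subsequence.

\begin{lemma}\label{limit}
The limit is a network, and its response matrix is the limit of the response matrices. Call an edge $u\to v$ \textbf{heavy} if $N(u,v)\to\infty$. Then every heavy edge lies within a class, and every class is strongly connected by its heavy edges.
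\end{lemma}

\begin{proof}
The $(u,u)$ entry of $Mh=I$ reads
\[
\sum_wN(u,w)\big(1-h(w,u)\big)+G(u,u)\kappa(u)=1.
\]
For $v\neq u$, the $(u,v)$ entry and the inequality $h(w,v)\geq h(w,u)h(u,v)$ then give
\[
N(u,v)\big(1-h(u,v)\big)=G(u,u)\kappa(u)h(u,v)+\sum_{w\neq v}N(u,w)\big(h(u,v)-h(w,v)\big)\leq h(u,v)\leq1.
\]
These two formulas show that $u\approx v$ if $u\to v$ is heavy.

Conversely, let $S$ be the set of vertices reachable from $u$ by heavy edges, and suppose $v\approx u$ lies outside $S$. Starting from $u$, the expected number of round trips from $u$ to $v$ and back tends to infinity. Each of them uses an edge $x\to y$ leaving $S$. But such an edge is used $h(u,x)N(x,y)$ times on average, and this is bounded. This contradiction proves the claims about heavy edges.

The limit $\bar h$ of $h$ depends only on the classes of its arguments. Its boundary block is invertible, because the boundary block of $G$ tends to $(I-\lim L)^{-1}$. So different boundary vertices lie in different classes. The limit is obtained by contracting connected sets and deleting edges, and hence it is circular planar.

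Let $\bar\gen$ be the matrix of rates of the limit. In $hM=I$, add up the columns in each class. All the terms $N(u,v)$ with $u\approx v$ cancel, and the others have finite limits. We obtain
\[
\bar h\,\diag(g_C)\,(\kappa-\bar\gen)=I.
\]
Thus $\kappa-\bar\gen$ is invertible, so every class has a path to the boundary. The boundary block of its inverse is $(I-\lim L)^{-1}$, so the response matrix is $\lim L$.
\end{proof}

\begin{proposition}\label{limitmoves}
Suppose that $\Gamma_s$ converges to $\Gamma$ and $\Gamma_s'$ converges to $\Gamma'$. If $\Gamma_s$ and $\Gamma'_s$ are connected by at most $\mu$ moves for every $s$, then so are $\Gamma$ and $\Gamma'$.
\end{proposition}

\begin{proof}
Pass to a subsequence on which the intermediate directed graphs and the eliminated vertices are fixed, and all the intermediate networks converge. It is then enough to treat the case where $\Gamma_s'$ is obtained from $\Gamma_s$ by eliminating one vertex $w$. The Green function of $\Gamma'_s$ is a restriction of that of $\Gamma_s$. So the classes are the same, apart from the removal of $w$, and
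\begin{equation}\label{traffic}
N'(u,v)=N(u,v)+\frac{N(u,w)N(w,v)}{d},\qquad\text{where } d=\sum_vN(w,v).
\end{equation}
The $(w,w)$ entry of $hM=I$ gives $d=1+\sum_{u\neq w}h(w,u)N(u,w)$. Let $C$ be the class of $w$.

Suppose $C=\{w\}$. Then no edge at $w$ is heavy and $d\geq1$, so \eqref{traffic} shows that $\Gamma'$ is obtained from $\Gamma$ by eliminating $w$. The numbers of neighbors, in-neighbors and out-neighbors of $w$ cannot increase in the limit. So this elimination is a move.

Suppose $C\neq\{w\}$. We claim that $\Gamma'=\Gamma$. A heavy edge leaves $w$, so $d\to\infty$, while $N(u,w)$ and $N(w,v)$ are bounded for $u,v\notin C$. The two expressions for $d$ give
\[
\frac1d\sum_{v\in C}N(w,v)\to1,\qquad\frac1d\sum_{u\in C}N(u,w)\to1.
\]
For $u,v\notin C$, the last term of \eqref{traffic} tends to zero. For $u\notin C$, its sum over $v\in C\setminus\{w\}$ is $N(u,w)+o(1)$. For $v\notin C$, its sum over $u\in C\setminus\{w\}$ is $N(w,v)+o(1)$. Hence all the rates between classes agree in the limit.
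\end{proof}

In the cases we need, the limit is easy to identify.

\begin{lemma}\label{fast}
Consider a sequence of networks on a fixed directed graph, and a possibly empty family of vertex-disjoint directed cycles, each containing at most one boundary vertex. Suppose that the rates along the cycles are $(1+o(1))/\varepsilon$, where $\varepsilon\to0$, and that all the other rates have finite limits. Suppose that contracting the cycles and using these limiting rates gives a network $\Gamma$. Then the sequence converges to $\Gamma$.
\end{lemma}

\begin{proof}
Fix $u$, and let $y=G(u,\cdot)/\lambda$, where $\lambda=\max(1,\max_vG(u,v))$. Then $y(\kappa-\gen)=e_u/\lambda$, where $e_u$ is a standard basis vector. Take a subsequence on which $y$ and $1/\lambda$ converge. Multiplying the equation by $\varepsilon$ shows that $\lim y$ is constant on each cycle, so it is a vector $\bar y$ indexed by the vertices of $\Gamma$. Adding up the columns in each cycle gives $\bar y(\kappa-\gen_\Gamma)=e_u\lim\lambda^{-1}$. If $\lambda\to\infty$, then $\bar y\neq0$ is in the kernel of an invertible matrix. So $\lambda$ is bounded, and $G$ converges to the Green function of $\Gamma$.

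It follows that $L$, $h$ and $N$ converge. The Green function of $\Gamma$ is invertible, so the classes are exactly the vertices of $\Gamma$. The rates of the limit are those of $\Gamma$, rescaled at interior vertices.
\end{proof}

To \textit{add a spike} at $b_i$ with parameter $t>0$ is to make $b_i$ interior and join it to a new $i$th boundary vertex by edges of rate $1/t$ in both directions. A network is \textit{spiked} if it is obtained by adding a spike at every boundary vertex of some network. We then write $a_i$ for the old boundary vertices and $\rho_i$ for the rates of the spikes, so that \eqref{LH} holds. The next construction replaces vertices by directed cycles, a device also used in \cite{Pos}.

\begin{lemma}\label{approx}
Let $\Gamma$ be a spiked network. There are triangulated networks $T(\Gamma,\varepsilon)$, with the same $\rho$ and no dominated vertex, which converge to $\Gamma$ as in Lemma \ref{fast} when $\varepsilon\to0$. Their triangulation and apexes depend only on the graph of $\Gamma$, and their rates depend continuously on those of $\Gamma$.
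\end{lemma}

\begin{proof}
Draw $\Gamma$ in the $2n$-gon with its spikes along the sides $b_ia_i$. Add edges to its underlying graph to obtain a $2$-connected simple plane graph $U$ whose outer cycle is the polygon.

Let $v$ be an interior vertex of $\Gamma$, with neighbors $w_1,\dots,w_d$ in $U$ in counterclockwise order. Replace $v$ by a small counterclockwise cycle $v_1\to\dots\to v_d\to v_1$ with rates $1/\varepsilon$, so that $v_j$ faces $w_j$. Give $v_j$ one more edge, of rate $c(v,w_j)+\varepsilon$. It leads to the copy of $w_j$ which faces $v$, or to $w_j$ itself if this is a boundary vertex. Draw each pair of opposite edges so that both keep to the left. The two edges out of each $v_j$ are then consecutive around $v_j$. Close them up to a thin black triangle with apex $v_j$.

For $v=a_i$, number the neighbors so that the outer face lies between $w_d$ and $w_1$, and take $v_1$ as the new $a_i$. It remains on the outer face. Draw the sides of the $2n$-gon around the whole picture, and let the edge out of $b_i$ lead to the new $a_i$. Collapse each uncolored two-sided region to an edge, and cut the other uncolored regions into white triangles. This defines $T(\Gamma,\varepsilon)$, and Lemma \ref{fast} applies.

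Join all the $b_i$ to an extra vertex. The graph $U$ remains $2$-connected, so the edge $vw_j$ lies on a cycle through the extra vertex. This gives two paths from $v$ to the boundary which meet only in $v$, one of them starting with $vw_j$. They lift to directed paths from $v_j$ which meet only in $v_j$. So $v_j$ is not dominated.
\end{proof}

\section{The Space of Response Matrices}

\subsection{Collars}

If two networks have the same response matrix, their approximations from Lemma \ref{approx} need not. We will correct this near the boundary.

To \textit{add a boundary edge} with parameter $t>0$ is to increase one rate $c(b_i,b_{i\pm1})$ by $t$. A \textit{collar} is a finite sequence of additions of boundary edges and spikes. These are directed versions of operations used in \cite{CIM,LP}. For $u\in\R^n$, write $\nu=Lu$ and $d_i=u_{i+1}-u_i$. The operations change the space of pairs $(\nu,d)$ by the following linear maps:
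\begin{equation}\label{ops}
\begin{aligned}
\text{edge } b_i\to b_{i+1}:&\quad \nu_i\mapsto\nu_i+td_i,\\
\text{edge } b_i\to b_{i-1}:&\quad \nu_i\mapsto\nu_i-td_{i-1},\\
\text{spike at } b_i:&\quad d_i\mapsto d_i+t\nu_i,\quad d_{i-1}\mapsto d_{i-1}-t\nu_i.
\end{aligned}
\end{equation}
In particular, a spike at $b_i$ replaces the entries of $L$ by
\begin{equation}\label{spike}
L'_{pq}=L_{pq}+sL_{pi}L_{iq},\qquad\text{where } s=\frac{t}{1-tL_{ii}}.
\end{equation}
We use these formulas to apply collars to any $L\in\Zs$ with non-negative off-diagonal entries.

\begin{lemma}\label{open}
For every such $L$, there is a collar for which the map from its parameters $\mathbf{t}\in\R_{>0}^r$ to the resulting matrix in $\Zs$ is a submersion on a dense open set.
\end{lemma}

\begin{proof}
The maps \eqref{ops} are one-parameter unipotent groups acting on the complex vector space $\{(\nu,d)\mid\sum d_i=0\}$. They generate a connected algebraic group, which is a product of finitely many of them \cite[Proposition 2.2]{Bor}. Use this product as the collar.

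Write $X_{\xi,\eta}$ for the operator which puts the coordinate $\eta$ in position $\xi$ and zero elsewhere. The Lie algebra of the group contains $X_{\nu_i,d_i}$. The bracket of this with the generator of the spike at $b_{i+1}$ is $-X_{\nu_i,\nu_{i+1}}$. Since $[X_{\nu_i,\nu_{i+1}},X_{\nu_{i+1},d_j}]=X_{\nu_i,d_j}$, the Lie algebra contains every $X_{\nu_i,d_j}$. These generate all translations of $L$ within $\Zs\otimes\mathbb{C}$. So the rational map in the statement is dominant, and it is a submersion outside a proper algebraic subset.
\end{proof}

\subsection{Circular Minors}

For symmetric matrices, the invariance of $\Omega^{\geq0}$ under boundary operations is part of \cite{CIM}.

\begin{lemma}\label{preserve}
Collars preserve $\Omega^{\geq0}$ and $\Omega^{>0}$.
\end{lemma}

\begin{proof}
Let $L\in\Omega^{\geq0}$ and let $(P;Q)$ be a circular pair of size $k$. A boundary edge can only change the first or last diagonal entry of the corresponding submatrix. So it adds to $L[P;Q]$ a non-negative multiple of a smaller circular minor, where the empty minor is $1$. If $i\in P\cup Q$, a spike at $b_i$ multiplies $L[P;Q]$ by $1+sL_{ii}>0$. Otherwise, by \eqref{spike}, it adds $sE(P;Q)$, where
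\[
E(P;Q)=-\det\begin{pmatrix}L_{PQ}&L_{Pi}\\ L_{iQ}&0\end{pmatrix}.
\]
We show by induction on $k$ that $E(P;Q)\geq0$. For $k=0$, it is zero.

The claim involves only off-diagonal entries, so we may transpose $L$ or reverse both $P$ and $Q$. Hence we may assume that $p_1,\dots,p_r,i,p_{r+1},\dots,p_k,q_k,\dots,q_1$ are in cyclic order, with $1\leq r\leq k$. Let $R_\alpha$ be the minor with rows $(P\setminus p_\alpha,i)$ and columns $Q$. Let $C_\beta$ be the minor with rows $P$ and columns $(Q\setminus q_\beta,i)$. Laplace expansion and the Desnanot--Jacobi identity give
\begin{gather*}
E(P;Q)=\sum_\alpha(-1)^{k-\alpha}L_{p_\alpha i}R_\alpha=\sum_\beta(-1)^{k-\beta}L_{iq_\beta}C_\beta,\\
R_\alpha C_\beta=E(P;Q)\,L[P\setminus p_\alpha;Q\setminus q_\beta]-E(P\setminus p_\alpha;Q\setminus q_\beta)\,L[P;Q].
\end{gather*}
Moving row $i$ to its place in the cyclic order shows that $(-1)^{k-r}R_\alpha$ is non-negative for $\alpha\leq r$ and non-positive for $\alpha>r$.

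Suppose $E(P;Q)<0$. Then some $R_\alpha$ and some $C_\beta$ are non-zero, and all the products $R_\alpha C_\beta$ are non-positive by induction. If $r=k$, all the $R_\alpha$ and $C_\beta$ are circular minors, which is a contradiction. If $r<k$, no two of the $R_\alpha$ can have opposite signs. So they vanish for all $\alpha\leq r$ or for all $\alpha>r$. By reversal, assume the latter.

In the columns $Q$, the rows $P\cup\{i\}$ have rank $k$, and their only linear relation is
\[
L[P;Q]\,L_{iQ}=\sum_{\alpha\leq r}(-1)^{r-\alpha}|R_\alpha|\,L_{p_\alpha Q}.
\]
Let $P'=(p_1,\dots,p_r)$. Choose $r$ columns $Q'\subset Q$ in which the rows $P'\cup\{i\}$ have rank $r$. The corresponding relation for $(P';Q')$ is a non-zero multiple of the one above. Its coefficients have the same weak signs, so the multiple is positive. By the Laplace expansion, $E(P;Q)$ is a positive multiple of $E(P';Q')\geq0$, which is again a contradiction.
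\end{proof}

In analogy with Lam's embedding of electrical networks in the Grassmannian \cite{Lam2}, we associate to $L\in\Zs$ the point of $\Gr(n-1,2n)$ given by
\[
V_L=\left\{x\in\R^{2n}\;\middle|\;x_{2i-1}=(-1)^i(Lu)_i,\ \ x_{2i}=(-1)^i(u_{i+1}-u_i)\text{ for some }u\in\R^n\right\}.
\]

\begin{lemma}\label{positive}
The set $\Omega^{>0}$ is dense in $\Omega^{\geq0}$, and $V_L$ is totally positive for every $L\in\Omega^{>0}$.
\end{lemma}

\begin{proof}
Circular minors are non-zero polynomials on $\Zs$. By Lemmas \ref{open} and \ref{preserve}, a collar with small generic parameters takes a given point of $\Omega^{\geq0}$ to a nearby point of $\Omega^{>0}$.

Put $x_{j+2n}=(-1)^nx_j$. The maps \eqref{ops} are composed of the operations $x_j\mapsto x_j+tx_{j\pm1}$, and each of these operations occurs. Such an operation adds $t$ times the Pl\"ucker coordinate indexed by $(J\setminus j)\cup\{j\pm1\}$ to the one indexed by $J$, whenever $j\in J$ and $j\pm1\notin J$. So a long enough collar takes every totally non-negative point to a totally positive point.

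Let $L\in\Omega^{>0}$. As $\delta\to0$, the space $V_{\delta L}$ tends to $V_0$, which is totally non-negative. Hence the long collar takes $V_{\delta L}$ to a totally positive point for some $\delta>0$. Shrinking its parameters to zero gives a path in $\Omega^{>0}$ back to $\delta L$.

Along this path, the Pl\"ucker coordinates indexed by cyclic intervals do not vanish. Indeed, the vanishing of $n-1$ consecutive coordinates $x_j$ says that $u$ is constant on an arc $A$ of the boundary and that $Lu$ vanishes on a set $P\subset A$ of size $n-|A|$. The circular minor with rows $P$ and columns outside $A$ is non-zero, so this forces $u$ to be constant. By part 3 of Theorem \ref{postnikov}, total positivity is both open and closed along the path. So $V_{\delta L}$ is totally positive, and rescaling the odd coordinates shows that $V_L$ is too.
\end{proof}

\begin{theorem}\label{range}
The set of response matrices of networks is $\Omega^{\geq0}$. Each of its elements is the response matrix of a network with at most $n^2$ vertices.
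\end{theorem}

\begin{proof}
By Theorem \ref{fomin} and Lemmas \ref{limit} and \ref{positive}, it suffices to approximate each $L\in\Omega^{>0}$ by response matrices of networks with $n^2$ vertices.

We first choose a triangulation. Applying a collar to the network with no edges gives a network with response matrix $L_0\in\Omega^{>0}$. Add spikes of rate one at all its boundary vertices. The space $W_{H_0}$ of the spiked network is obtained from $V_{L_0}$ by the operations $x_{2i}\mapsto x_{2i}+x_{2i+1}$, so it is totally positive. By Lemma \ref{approx}, a small perturbation of the parameters, and Proposition \ref{reduce}, there is a triangulated network $T_0$ whose graph $B$ is reduced and whose boundary measurement is totally positive. This graph has $F=(n-1)(n+1)+1=n^2$ faces.

Keep the edge signs of $T_0$ and vary the absolute values. By Theorem \ref{postnikov}, the rows of $K$ are always independent, and so are its interior columns. The pairs $(K,z)$ for which $zK$ vanishes in the interior columns therefore form a vector bundle over a connected base. Each coordinate of $z$ is real analytic on this bundle, and $T_0$ gives a point with $z=(1,\dots,1)$. So the pairs in which $z$ has no zero coordinate are dense.

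Now let $L\in\Omega^{>0}$ and $H=I+\delta L$. After we divide its odd coordinates by $\delta$, the space $W_H$ tends to $V_L$ as $\delta\to0$. Fix $\delta>0$ for which $W_H$ is totally positive, and choose $K$ with boundary measurement $W_H$. The form $\sum\sigma_jx_j$ vanishes on $W_H$, so it equals $zK$ for some $z$. Perturb $(K,z)$ within the bundle so that $z$ has no zero coordinate. Multiply the rows of $K$ by $z$, and multiply the boundary columns by positive numbers close to one so that their entries become $\sigma_j$. The result is a balanced function with Kasteleyn signs whose boundary measurement is close to $W_H$.

By \eqref{euler}, there are $F-n$ black triangles. By Lemma \ref{parity}, each of the $F-n$ vertices other than the $b_i$ is an apex at least once. So each is an apex exactly once, and no $b_i$ is an apex. By \eqref{kernel}, the space of harmonic functions has dimension $n$. A set of interior vertices with no outgoing edge would make this dimension larger. We thus have a triangulated network, with some matrix $H'$.

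The space $W_H$ determines $H$ continuously, since $x_{2i-1}+x_{2i}$ gives $u_{i+1}-u_i$ and the odd coordinates give $(H-I)u$. So $H'$ is close to $H$. With $\rho_i=1/\delta$, the response matrix $(H'-I)/\delta$ is as close to $L$ as we wish.
\end{proof}

The order of the bound $n^2$ is optimal. The set $\Omega^{\geq0}$ has dimension $n(n-1)$, and a planar network has fewer than six directed edges per vertex.

\subsection{Networks with the Same Response Matrix}

\begin{theorem}\label{main}
For two directed circular planar networks $\Gamma^1$ and $\Gamma^2$, the following are equivalent:
\begin{enumerate}
\item They have the same response matrix.
\item They are connected by a finite sequence of star-triangle moves and saddle moves.
\end{enumerate}
\end{theorem}

\begin{proof}
Moves preserve the response matrix. Conversely, suppose that both networks have response matrix $L$. Apply to both the collar of Lemma \ref{open}, with parameters $\mathbf{t}$. Then add spikes at all boundary vertices, with parameters $\tau$. This gives spiked networks $\Gamma^1(\mathbf{t},\tau)$ and $\Gamma^2(\mathbf{t},\tau)$ with a common response matrix $L(\mathbf{t},\tau)$. The two triangulations which Lemma \ref{approx} assigns to them do not depend on $\mathbf{t}$ or $\tau$. Let $\mu$ be the bound of Proposition \ref{generic} for these triangulations.

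Fix $\tau$, and fix $\mathbf{t}_0$ in the dense open set of Lemma \ref{open}. Adding a spike is a local diffeomorphism of $\Zs$, with inverse given by negating its parameter. So $\mathbf{t}\mapsto L(\mathbf{t},\tau)$ is a submersion at $\mathbf{t}_0$. For small $\delta>0$, it embeds a closed ball $D$ of radius $\delta$ and dimension $\dim\Zs$, centered at $\mathbf{t}_0$.

As $\varepsilon\to0$, the response matrix of $T(\Gamma^j(\mathbf{t},\tau),\varepsilon)$ tends to $L(\mathbf{t},\tau)$. The convergence is uniform on $D$, because Lemma \ref{fast} also applies when $\mathbf{t}$ runs through a convergent sequence. By invariance of the degree, we can choose $\varepsilon<\delta$ so that, for both $j=1$ and $j=2$, these response matrices cover a neighborhood of $L(\mathbf{t}_0,\tau)$ as $\mathbf{t}$ ranges over $D$.

Let $O_j$ be the set of parameter vectors obtained from the networks $T(\Gamma^j(\mathbf{t},\tau),\varepsilon)$, for $\mathbf{t}\in D$, by multiplying each rate out of an interior vertex by a number in $(1-\delta,1+\delta)$. It is open. The images of $O_1$ and $O_2$ in $\Zs$ contain a common open set. By Sard's theorem, almost every point of this set is a regular value of both response maps. The algebraically dependent vectors form a null subset of $O_j$. By Fubini's theorem, they form a null subset of almost every regular fiber. We can therefore choose generic triangulated networks $T^1_\delta$ and $T^2_\delta$, with parameters in $O_1$ and $O_2$, which have the same response matrix. They also have the same $\rho$.

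By Proposition \ref{generic}, $T^1_\delta$ and $T^2_\delta$ are connected by at most $\mu$ moves. By Lemma \ref{fast}, $T^j_\delta$ converges to $\Gamma^j(\mathbf{t}_0,\tau)$ as $\delta\to0$. So Proposition \ref{limitmoves} shows that $\Gamma^1(\mathbf{t}_0,\tau)$ and $\Gamma^2(\mathbf{t}_0,\tau)$ are connected by at most $\mu$ moves. The admissible $\mathbf{t}_0$ are dense, so the same two results extend this to all positive $\mathbf{t}$ and $\tau$.

It remains to remove the added edges and spikes. Let the parameter of the last operation tend to zero. For a boundary edge, a rate tends to its previous value. For a spike, the rates along a cycle of length two tend to infinity. In both cases, Lemma \ref{fast} identifies the limits as the networks before that operation. By Proposition \ref{limitmoves}, these are connected by at most $\mu$ moves, for all positive values of the remaining parameters. Repeating this for each operation in turn shows that $\Gamma^1$ and $\Gamma^2$ are connected by moves.
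\end{proof}

\end{document}
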